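# Hyperkähler fourfolds with b₂ ≥ 5 are of K3^[2] or generalized Kummer type

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Hwang [Hw] proved that every smooth surface germ in the moduli space of abelian surfaces is the period image of a Lagrangian fibration. We treat the global problem, where the total space is a compact irreducible hyperkähler fourfold.

**Theorem A.** *A compact hyperkähler fourfold with $b_2\ge5$ that admits a Lagrangian fibration is deformation equivalent to the Hilbert square of a K3 surface or to a generalized Kummer fourfold.*

When $b_2\ge 5$ there is an integral isotropic class. By the hyperkähler SYZ theorem of Engel and Mauri [EM], some deformation then has a Lagrangian fibration. This gives:

**Theorem B.** *Every compact hyperkähler fourfold with $b_2\geq5$ is of one of these two types.*

**Previous results.**

- Guan [Gu] showed that $b_2=23$ or $b_2\le 8$.
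- Markushevich [Ma] classified fibrations by compactified Jacobians of genus two curves, under hypotheses on the singular curves.
- Debarre, Huybrechts, Macrì and Voisin [DHMV] characterized K3$^{[2]}$ type by the existence of integral classes with $l^4=0$ and $l^2m^2=2$.
- By [EFGMS] and [EM], there are finitely many deformation types with $b_2\ge5$.
- The case $b_2=23$ was recently settled in [B23].

Beyond these results, we exclude $b_2=5,6,8$ and prove that $b_2=7$ forces Kummer type. The argument also reproves the case $b_2=23$. We do not treat $b_2=3,4$.

The bibliography of [B23] lists a 2026 preprint by Baji, *Classification of compact hyper-Kähler fourfolds*. I have not seen it, and its results may overlap with ours. Theorem A uses the recent preprint [KOS], and Theorem B also uses [EM].

**Method.** We count degenerations over a general line in the base. The Radon transform bounds their number from below, and Borcherds products bound it from above. Fu, Wang and Zheng [FWZ] used a coarser comparison of this kind to bound $b_2$. Combined with a Chern number identity, our bounds force polarization type $(1,1)$ or $(1,3)$. We then recover a K3 or abelian surface from a vector-valued modular form.

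## 2. The fibration and its cusps

### Setup

Let $f:X\to B$ be the fibration. After deforming it (see [FWZ, §2.1]), we assume that $X$ is projective and very general. Then $X$ has Picard number two. The transcendental part $\mathsf T\subset H^2(X,\mathbb Q)$ has dimension $b_2-2\ge3$, and its Hodge endomorphisms are scalars. By [HX], $B=\mathbb P^2$.

We use the following notation.

- $h=f^*\mathcal O(1)$, $\Delta\subset B$ is the discriminant, and $L\subset B$ is a general line.
- $\Lambda$ is the local system $H_1(X_b,\mathbb Z)$, and $\mathbb V=\Lambda_{\mathbb Q}$.
- $\theta$ is the primitive polarization of $\Lambda$, of type $(1,e)$. It also denotes a class in $NS(X)_{\mathbb Q}$ inducing that polarization.
- $K=\Lambda^\vee/\Lambda\cong(\mathbb Z/e)^2$.
- $E$ is the Hodge bundle. The symplectic form identifies it with $T_B$. Along $L$, $T_B$ is its Deligne extension with residues in $(-1,0]$; see [FWZ, §4.1].

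Put $q=b_3/4$ and $N=248-b_2+q$. By [Gu], $(b_2,q)$ is one of
$$(23,0),\quad(8,0),\quad(7,0),\quad(7,2),\quad(6,q)\ (q\le4),\quad(5,q)\ (q\le9).$$
Thus $N=225$ or $240\le N\le252$. Salamon's relation and $\chi(\mathcal O_X)=3$ give
$$\chi_{\rm top}(X)=12(252-N),\qquad \sqrt{\rm td}\,[X]=N/288. \tag{1}$$

### Singular fibres

For primitive $v\in\Lambda$, define its *divisibility* $j$ by $\theta(v,\Lambda)=j\mathbb Z$. Write $T_{v,k}(x)=x+k\theta(x,v)v$, with signs chosen so that degenerations have $k>0$. The *multiplicity* of $(v,k)$ is $m=kj$.

Since $h^\perp\cap NS(X)_{\mathbb Q}=\mathbb Qh$, the preimage of an irreducible curve in $B$ is irreducible. By [KOS], there are no multiple fibres in codimension one. So the fibres over $s\in L\cap\Delta$ are reduced. The classification of singular fibres [Mt, HO, Ki] leaves two cases.

*Type I.* The monodromy is $T_s=T_{v,k}$. The fibre is a cycle of $m$ elliptic ruled surfaces. Each double curve has first homology $v^\perp/\mathbb Zv$, hence $\theta$-degree $e/j$. We call $(v,k)$ the *cusp* at $s$.

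*Additive types II, III, IV.* Put $\chi=2,3,4$ respectively. Near the fibre, $f^{-1}(L)$ is topologically $(S\times E')/G$. Here $S$ is an elliptic fibration with that Kodaira fibre, and $E'$ is an elliptic curve. The group $G$ is either trivial or the group of torsion sections of $S$, of order $\chi-1$, and it acts freely on $E'$ by translations.

Let $\Lambda_s\subset\Lambda$ be the homology of a smooth fibre of $S$, of $\theta$-degree $\delta$. The singular curve $E'/G$ then has degree $e/\delta$. The three types have Weierstrass equations
$$y^2=x^3+ax+b,\qquad y^2=x(x^2+ax+b),\qquad y^2+axy+by=x^3, \tag{2}$$
with $a(0)=b(0)=0\ne b'(0)$.

Replacing $a$ by $a+\varepsilon$ splits the fibre into $I_1+I_{\chi-1}$ and preserves the torsion sections. So $T_s$ is a product of two transvections preserving $\Lambda$. They have data $(v_1,1/\delta)$ and $(v_2,(\chi-1)/\delta)$, where $v_1,v_2$ is a basis of $\Lambda_s$. We call these the two *cusps* at $s$. The first has multiplicity $1$. The second has multiplicity $(\chi-1)/|G|$, which is the number of components of $X_s$.

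### Numerical invariants

Let $d=\sum_s\operatorname{rk}(T_s-1)$ be the number of cusps. Let $n_j$ be the total multiplicity of the cusps of divisibility $j$, and put
$$n=\sum_j n_j\ge d,\qquad w=\sum_{\rm cusps}k=\sum_j n_j/j .$$

A lattice in $\mathbb V$ is *admissible* if the transvections of all cusps preserve it. With its primitive polarization, it has its own invariants $e,n_j,n$. We always have $n\ge d$.

A cusp acts on $\Lambda/e\Lambda^\vee$ by the $mj$-th power of an elementary transvection in $SL_2(\mathbb Z/e)$. It acts on $K$ by the $(me/j)$-th power of one. The product of all cusps is the identity. Abelianizing gives
$$\sum_j jn_j\equiv\sum_j (e/j)n_j\equiv0\pmod{\gcd(e,12)}. \tag{3}$$

The next lemma extends a formula of Sawon [Sa].

**Lemma 1.** $ew^2=4N$.

*Proof.* Normalize the Beauville–Bogomolov form by $Q(h,\theta)=1$. Since $h^2\theta^2=2e$, the Fujiki relation reads $\alpha^4=3e\,Q(\alpha)^2$.

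On $Y=f^{-1}(L)$, the Hamiltonian vector fields give an injection $\Omega_{Y/L}\to f^*T_B$. Its cokernel is an invertible sheaf on the critical scheme. Since $h^2|_Y=0$, the class $c_2(X)|_Y=c_2(Y)$ is the class of that scheme.

The critical scheme has multiplicity $1$ along a double curve and $\chi$ along the singular curve of an additive fibre. Therefore $c_2h\theta=ew$, and so $c_2\alpha^2=ew\,Q(\alpha)$. Now apply (1) and the Hitchin–Sawon identity $(c_2\alpha^2)^2=384\sqrt{\rm td}\,[X]\,\alpha^4$ [HS]. ∎

We have $\dim IH^1(L,\mathbb V)=d-8$, and $\mathsf T$ embeds in this group [FWZ, §3]. It is the whole transcendental part, since $h^{2,0}=h^0(T_B|_L(-2))=1$.

**Lemma 2.** *The period map is generically finite. Its image lies in no Humbert surface, and the monodromy is Zariski dense in $Sp_4$.*

*Proof.* The image of $H^2(X)$ in the cohomology of a fibre has rank one. So the only invariants in $\wedge^2\mathbb V$ are the multiples of $\theta$. By [Ba], the period map is constant or generically finite.

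Suppose it is constant. Then $\mathbb V_{\mathbb C}=U\oplus\bar U$ with finite monodromy. The invariant Hermitian form on $U$ is unique up to scale, so $U$ is irreducible. There is an additive point, where $U$ has eigenvalues $1$ and a nonreal number. Hence $U\not\cong\bar U$. So $\operatorname{End}\mathbb V$ is an imaginary quadratic field. It acts on $\mathsf T$ by Hodge endomorphisms, a contradiction.

Suppose the image is dense in a Humbert surface. The extra Néron–Severi class gives a nontrivial sign character in $\wedge^2\mathbb V$. But no $T_s$ has eigenvalue $-1$ on $\wedge^2\mathbb V$.

The generic Hodge group is therefore $Sp_4$, and the connected algebraic monodromy group is a nontrivial normal subgroup of it. ∎

## 3. The lower bound

For $b\in B$, let $\ell_b$ be the corresponding line in the dual plane $\check B$.

**Proposition 3.** *We have $d\ge b_2+7\ge12$. If $n=12$, then $b_2=5$ and $q\le1$. If moreover $q=0$, then $\mathbb V$ is the homology of the curves $y^2=F|_{\ell_b}$, for a plane sextic $F$ whose singularities are all of type $A$.*

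*Proof.* The Radon transform is an equivalence between perverse sheaves modulo constant ones on $B$ and on $\check B$. Its inverse is the dual Radon transform [Br]. By the decomposition theorem, the transform of $IC(\mathbb V)$ is a sum of shifted constant sheaves and one simple nonconstant perverse sheaf $\mathcal M$.

Let $r$ be the generic rank of $\mathcal M$. The generic stalk of the transform is $IH^1(L,\mathbb V)$, and $\mathsf T$ lies in its constant part. Thus $d-8\ge b_2-2+r$.

Suppose $r=0$. Then $\mathcal M$ is supported on a curve $Z$, since a point would transform to a line. By inversion, $\mathbb V_b$ is a summand of $\bigoplus_{z\in Z\cap\ell_b}\mathcal M_z$. By Lemma 2, $\mathbb V$ stays irreducible on the incidence surface $\{(b,z):z\in Z\cap\ell_b\}$. By adjunction it is pulled back from $Z$ there. So $\mathbb V$ is constant on a one-parameter family of lines, contradicting Lemma 2. Hence $r\ge1$.

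Now let $n=12$. Then $d=12$, $b_2=5$, $r=1$, and all multiplicities equal one. So $\mathcal M$ is the intersection complex of a quadratic character, defining a double plane $y^2=F$. Let $S$ be a smooth model of it, with irregularity $q'$.

The inverse transform of $\mathcal M$ is $IC(\mathbb V)\oplus\mathbb Q^{2q'}[2]$. So the curves $C_b:y^2=F|_{\ell_b}$ have genus $2+q'$. The incidence variety is a $\mathbb P^1$-bundle over $\check B$, so this transform has
$$\mathbb H^0=\mathbb H^{-1}(\mathcal M)\oplus\mathbb H^1(\mathcal M),$$
of dimension $4q'$. It follows that $\dim IH^2(B,\mathbb V)=2q'$.

Let $P_i={}^p\mathcal H^i(Rf_*\mathbb Q[4])$. A summand of $P_1\cong P_{-1}$ with support of codimension $c$ contributes to $R^{3+c}f_*\mathbb Q$. The fibres are surfaces and are irreducible in codimension one, so $P_{-1}=IC(\mathbb V)$. Shen and Yin [SY] prove $\dim\mathbb H^0(P_{-1})=h^{1,2}(X)$. Hence $q'=q$.

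Since $IH^1(L,\mathbb V)$ occurs in $H^2$ of a blow-up of $S$, we have $p_g(S)>0$.

Suppose $q\ge2$. All one-forms on $S$ are anti-invariant, so their wedge products are invariant and vanish. By Castelnuovo–de Franchis, $S$ fibres over a hyperelliptic curve $C$ of genus $q$. The general fibre maps birationally to a plane curve, which has degree at least $3$ because $p_g>0$. So $C_b\to C$ has degree at least $3$. Riemann–Hurwitz gives $2q+2\ge3(2q-2)$, so this map is étale. Then $C_b$ has constant moduli, contradicting Lemma 2.

If $q=0$, then $F$ is a sextic, with ADE singularities because $p_g>0$. A point of type $D$ or $E$ would give monodromy of type $I_a^*$, $II^*$, $III^*$ or $IV^*$ around the dual line. These types do not occur. ∎

## 4. The upper bounds

Let $\Phi$ be a modular form with values in $\operatorname{Sym}^aE\otimes(\det E)^\kappa$, for an arithmetic group containing the transvections of all cusps. Half-integral weights and multipliers are handled by taking powers.

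Given a cusp $(v,k)$, choose a rational symplectic basis starting with $v$, so that $T_{v,k}$ acts by $\tau_{11}\mapsto\tau_{11}+k$. Define $\operatorname{ord}_{v,k}\Phi$ to be $k$ times the least exponent of $e^{2\pi i\tau_{11}}$ in the Fourier expansion.

**Lemma 4.** *The form $\Phi$ pulls back to a section of $\operatorname{Sym}^aT_B\otimes\mathcal O(3\kappa)$. Its order at $s\in L\cap\Delta$ is at least the sum of $\operatorname{ord}_{v,k}\Phi$ over the cusps at $s$. If the section is nonzero, then*
$$\sum_{\rm cusps}\operatorname{ord}_{v,k}\Phi\le a+3\kappa .$$

*Proof.* The inequality follows from the local claim, because $\operatorname{Sym}^aT_B\otimes\mathcal O(c)$ has no sections for $c<-a$. At a point of type I, the local claim is immediate from the Fourier expansion.

At an additive point, write the period matrix as $\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$, adapted to $\Lambda_s\oplus\Lambda_s^\perp$. The function $\tau(t)$ defines an elliptic fibration (2). Let $\varpi$ be the corresponding period of its invariant differential, and put $G_2=\frac{\pi i}6E_2(\tau)$. The following are invariant under $SL_2(\mathbb Z)$:
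$$\zeta=\varpi z,\qquad\rho=\tau'+G_2z^2,\qquad\text{the frame }\ (\varpi\,dx_1,\ dx_2+G_2z\,dx_1)\text{ of }E .$$
The monodromy is finite, so $z\to0$, and $|\varpi|\asymp|t|^{-\chi/12}$. Thus $\zeta$ and $\rho$ are holomorphic at $t=0$, $\operatorname{Im}\rho(0)>0$, and the frame generates $T_B|_L$.

Now perturb (2) by $\varepsilon$, keeping $\zeta(t)$ and $\rho(t)$ fixed. For small $(t,\varepsilon)$ all nonzero periods are large. So $z$ and $G_2z^2$ are small when $\tau$ is taken in the fundamental domain, and the matrix stays in Siegel space.

In the frame above, $\Phi$ becomes a holomorphic function of $(t,\varepsilon)$ off the discriminant. For $\varepsilon\ne0$ the discriminant consists of two type I degenerations, which realize the two cusps. There $\Phi$ extends and vanishes to the required orders. By Hartogs it extends over the origin, and letting $\varepsilon\to0$ proves the claim. ∎

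**Proposition 5.** *An admissible lattice satisfies $n\le3\kappa$ whenever $e$ has a divisor $t$ in the following table.*

| $\kappa$ | $t$ |
|---|---|
| 10 | 1 |
| 8 | 2 |
| 6 | 3 |
| 5 | 5 |
| 4 | 10, 15, 16, 18, 25, 27, and every prime $p\ge7$ |
| 3 | 25, 27, 48, 61, and $3p^2$ for every prime $p\ge7$ |

*Proof.* Let $\vartheta_a=\vartheta(\tau,az)$, where $\vartheta$ is the odd Jacobi theta function. Consider two kinds of Jacobi forms:

- $\eta^{24-3l}\vartheta_{a_1}\cdots\vartheta_{a_l}$ with $l\le8$, of weight $12-l$ and integral index $\frac12\sum a_i^2$;
- products of three *quarks* $\vartheta_a\vartheta_b\vartheta_{a+b}/\eta$ with $a,b>0$, of weight $3$ and index $\sum(a^2+ab+b^2)$.

Their Gritsenko lifts are paramodular forms whose level is the index. These lifts are Borcherds products [GPY, §8], so they vanish only on Humbert surfaces. The lift of a Jacobi cusp form is a cusp form.

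By the order function of [GSZ], a form of the first kind is cuspidal unless $l=8$ and some real $x$ satisfies $a_ix\equiv\frac12\pmod 1$ for all $i$. A form of the second kind is cuspidal unless some $x$ satisfies $ax\equiv bx\equiv\pm\frac13$ for all three quarks.

For $t=1,2,3,5$, take $l=2,4,6,7$.

For weight $4$, the integers $14$, $20$ and all integers $\ge22$ are sums of eight positive squares. Cuspidality is automatic when $4\nmid t$. For $t=16$, use $(1,1,1,1,2,2,2,4)$.

For weight $3$, use the quark indices
$$25=3+3+19,\quad27=7+7+13,\quad48=7+13+28,\quad61=7+27+27 .$$
For $p\ge7$, Hurwitz's theorem gives $p^2=a^2+b^2+c^2$ with $a,b,c>0$. Exactly two of these are divisible by $3$. So the quarks $(a,a),(b,b),(c,c)$ give a cusp form of index $3p^2$.

A paramodular cusp form of level $e$ has order at least $m$ at each cusp. If $t=e$, we conclude by Lemmas 2 and 4.

To pass from level $e/p$ to level $e$, multiply the forms attached to the $p+1$ lattices $\Lambda+\mathbb Zg$, where $g\in K$ has order $p$. If $p\nmid j$, the multiplicity of the cusp is unchanged in each. If $p\mid j$, it becomes $pm$ for $g=v/p$, and is at least $m/p$ for the other $p$ lattices. So the average is at least $m$, and the bound persists. ∎

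**Proposition 6.** *The following inequalities hold.*

1. *If $e=2$, then $3n_1+n_2\le60$.*
2. *If $e=8$, then $n_1+\frac23(n_2+n_4)+n_8\le12$.*
3. *If $e=12$, then $n_1+n_3+n_4+n_{12}\le12$, and*
$$\begin{aligned}3(n_1+n_{12})+4(n_2+n_6)+(n_3+n_4)&\le36,\\(n_1+n_{12})+4(n_2+n_6)+3(n_3+n_4)&\le36.\end{aligned}\tag{4}$$

*Proof.* On a lattice of odd degree, symmetric line bundles correspond to quadratic forms $\epsilon$ refining $\theta$ modulo $2$. At a cusp, their theta functions have exponents $kx^2/2$ with $x\in\mathbb Z+\epsilon(v)/2$. In rank two, the odd form takes the value $1$ on all three nonzero vectors, and each even form does so on exactly one.

For a principal polarization, the even theta constants and the gradients of the odd theta functions vanish only on products. These have $(a,\kappa)=(0,\frac12)$ and $(1,\frac12)$ respectively. Write $\Lambda=U\oplus U'$, with summands of degrees $1$ and $e$.

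(1) The odd form on $U$, extended by zero on $U'$, is $Sp(\Lambda)$-invariant. It has two extensions, both odd, to each of the three principal overlattices. Multiply the six gradients.

A cusp with $j=1$ has order at least $6m/8$. A cusp with $j=2$ becomes $(v/2,2m)$ in one overlattice, and one of the two forms there takes the value $1$ on $v/2$. So its order is at least $m/4$. Lemma 4 gives $\frac34n_1+\frac14n_2\le15$.

(2) For $e=4$ or $12$, put $\Lambda_0=\Lambda+K[2]=U\oplus\frac12U'$. The resulting decomposition of $\Lambda_0/2$ is $Sp(\Lambda)$-invariant. A cusp behaves as follows in $\Lambda_0$.

| 2-part of $j$ | primitive vector modulo 2 | multiplicity |
|---|---|---|
| 1 | in the first summand | $m$ |
| 2 | in neither summand | $2m$ |
| 4 | in the second summand | $m$ |

For $e=4$, take the theta constant whose form is odd on both summands. It has order at least $m/8$ for $j=1,4$.

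For $e=8$, average this over the three overlattices of type $(1,4)$. For $j=1,2,4,8$, the three orders are at least $m/8$ times
$$(1,1,1),\qquad(2,0,0),\qquad(0,1,1),\qquad(2,\tfrac12,\tfrac12).$$
Lemma 4 gives (2).

(3) Averaging the same theta constant over the four overlattices of type $(1,4)$ gives the first inequality.

Here $\Lambda_0$ has type $(1,3)$. For odd $\epsilon$, there are two independent odd theta functions and one even one. Let $y_\epsilon$ be the value of the even one at the origin. It vanishes exactly when the origin is a base point. This happens only on polarized products of elliptic curves [BL, §10.1].

At a cusp of $\Lambda_0$ of divisibility $1$, the order of $y_\epsilon$ is at least $m/8$ if $\epsilon(v)=1$.

At a cusp of divisibility $3$, the residue of $2x$ modulo $3$ labels the eigenspaces of translation by $v/3$. The involution $-1$ exchanges the two nonzero residues, so the even function lies in their span. Hence $3\nmid2x$. The order is therefore at least $m/24$ if $\epsilon(v)=1$, and at least $m/6$ if $\epsilon(v)=0$.

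Multiply the three $y_\epsilon$ for which $\epsilon$ is odd on the first summand and even on the second. In the three rows of the table, $\epsilon(v)=1$ for three, two and one of them respectively. For $j=1,2,4,3,6,12$, the product thus has order at least $m/8$ times $3,4,1,1,4,3$. This gives the first line of (4). The other three odd forms give the second. ∎

## 5. Torsion sections

Let $g\in K$ have order $p\in\{2,5\}$ and be fixed by all cusps. Translation by $g$ is a birational map of $X$ preserving the symplectic form and $h$. It therefore acts trivially on $\mathsf T$ and on $NS(X)$, so it is an automorphism.

Its fixed locus consists of points and of K3 or abelian surfaces $Z$. Each $Z$ is symplectic, so it dominates a component of $\Delta$. Put $w_Z=Zh\theta/e$.

On a type I fibre, $g$ has fixed points exactly when it lies in the toric part, that is, when $\langle g\rangle=\langle v/p\rangle$. It then fixes the double curves. On an additive fibre, fixed points occur only for type III with $g=v_1/2$, and then $g$ fixes the singular curve. We obtain:

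**(∗)** *The sum $\sum w_Z$ equals the sum of $k$ over the cusps with $\langle v/p\rangle=\langle g\rangle$. Each $Z$ accounts for cusps of a single divisibility $j$, and $w_Z\in\frac1j\mathbb Z$.*

**Lemma 7.** *Let $p=2$. Let $\nu$ be the number of fixed K3 surfaces, and let $4q^-$ be the dimension of the anti-invariant part of $H^3(X)$. Then $q^-\in\mathbb Z$, and*
$$Z^2=3e\,w_Z^2,\qquad\sum_Z Z^2=32-4b_2+4q+8(\nu-q^-).$$

*Proof.* The involution preserves the hyperkähler structure, so its eigenspaces on $H^3$ are quaternionic. Hence $q^-\in\mathbb Z$.

Blow up the fixed surfaces and divide by $g$. The result is a primitive symplectic variety, so it satisfies the Fujiki relation [BaL]. If $D$ is the exceptional divisor over $Z$, then
$$(\alpha+xD)^4=\alpha^4-6x^2Z\alpha^2+x^4Z^2$$
is a multiple of the square of a quadratic form. It follows that $Z\alpha^2=ew_ZQ(\alpha)$ and $Z^2=9(ew_Z)^2/(3e)$.

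Let $u$ be the number of isolated fixed points, and put $\Sigma=\sum Z^2$. The holomorphic Lefschetz formulas for $\mathcal O_X$ and $\Omega_X$ read
$$48=u+8\nu+\Sigma,\qquad-8(b_2-2)+8q-16q^-=-u-24\nu+\Sigma .$$
Adding them gives the second formula. ∎

## 6. Families of type (1,3)

Let $(J,\mathcal L)$ be a $(1,3)$-polarized abelian surface that is not a polarized product. Then $|\mathcal L|$ defines a finite map $\pi:J\to\mathbb P^2$ of degree six.

For smooth $C_b\in|\mathcal L|$, put $A^J_b=\ker(\operatorname{Jac}C_b\to J)$. This surface has type $(1,3)$. It is not a polarized product, because a Jacobian is indecomposable. The family $A^J$ underlies Debarre's Lagrangian fibration of a fourfold of Kummer type [De].

**Lemma 8.** *All members of $|\mathcal L|$ are reduced. Exactly one of the following holds.*

- *$J$ has no elliptic subgroup of degree $2$, and only finitely many members are reducible.*
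- *$J$ has one such subgroup $E_1$.*
- *$J$ has three, with $E_iE_j=1$ for $i\ne j$ and $\mathcal L\equiv E_1+E_2+E_3$.*

*In the last two cases there is exactly one curve $\Gamma_0$ of reducible members. It is birational to each $J/E_i$. Its general member is a translate of $E_1$ plus a genus two curve, or a sum of translates of $E_1,E_2,E_3$, respectively.*

*Proof.* By the Hodge index theorem, in any decomposition $C=C_1+C_2$ one summand has square zero and degree at most $3$. There is no elliptic curve of degree $1$. So that summand is a reduced elliptic curve of degree $2$ or $3$, and the other is reduced too. Degree $3$ gives $C_1^2=C_2^2=0$, hence finitely many members.

If $E_1$ has degree $2$, then $\mathcal L-E_1$ is principal and $(\mathcal L-2E_1)^2<0$. So each translate of $E_1$ lies in a unique member, which contains no other translate.

A second such curve has $E_1E_2=1$ by the index theorem, and then $\mathcal L-E_1-E_2$ is a third. A fourth would meet each of these once and so have degree $3$. ∎

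**Proposition 9.** *Let $\Lambda'$ be an admissible lattice with $e=3$, $n_1=18$ and $n_3=0$.*

*(a) Its family of abelian surfaces is $A^J$ for some $J$ as above, under an isomorphism $B\cong|\mathcal L|$.*

*(b) Either $d=18$, or $\Lambda'/2$ is irreducible.*

*Proof of (a).* **Step 1: a tensor that determines the surface.** Let $A$ be a non-product $(1,3)$ surface with a level structure on the kernel $K$ of its polarization. We get a $K$-equivariant sextuple cover $\phi:A\to\mathbb P^2$.

Duality gives a functional $\lambda:\phi_*\mathcal O_A\to\omega_{\mathbb P^2}\otimes\det E^*$, and the pairing $\lambda(ab)$ is perfect. Put $\mathcal F=\ker\lambda\cap\ker\operatorname{tr}$. This bundle has rank four, and $H^1(\mathcal F(i))=0$ for $i\ne0$. Horrocks' theorem gives $\mathcal F=\Omega_{\mathbb P^2}\otimes E^*$; compare [Ca]. The pairing $g$ on $\mathcal F$ is the product of the two wedge pairings.

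The cubic form $c(a)=\lambda(a^3)$ on $\mathcal F$ has two components. One lies in $H^0(T_{\mathbb P^2})^K\otimes E=0$. The other is
$$\mathfrak t\in\mathsf H\otimes\operatorname{Sym}^3E\otimes\det E^*,\qquad\mathsf H=\langle x^3+y^3+z^3,\ xyz\rangle .$$

In a fibre of $\phi_*\mathcal O_A$, take $u\perp\mathcal F$ with $\lambda(u)=1$ and $\lambda(u^2)=0$. For $a,b\in\mathcal F$ we have
$$ab=g(a,b)u+c(a,b)+r(a,b),\qquad r(a,b)=\lambda(abu),$$
where $c(a,b)\in\mathcal F$ is dual to the polarized cubic. Associativity says that the curvature-type tensor
$$g(c(a,b),c(a',b'))-g(c(a,b'),c(a',b)) \tag{5}$$
is, up to sign, the Kulkarni–Nomizu product of $g$ and $r$. This determines $r$. Associativity for $\lambda(aba'u)$ then determines $\lambda(a'u^2)$, and associativity for $\lambda(abu^2)$ determines $\lambda(u^3)$.

All structure constants are thus universal polynomials in $\mathfrak t$. We draw three consequences.

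(i) The pair $(E,\mathfrak t)$ determines $A$, functorially for isomorphisms.

(ii) If $\mathfrak t$ has bounded coefficients in a frame $e_1,e_2$ of $E$, then $\int_A|e_1\wedge e_2|^2$ is bounded below. To see this, write $\lambda=\sum\lambda_p\operatorname{ev}_p$ over an unramified fibre. Then $e_1\wedge e_2=\lambda_p\,\phi^*(dx\wedge dy)$ at $p$. The values $u(p)$ are locally bounded on $\mathbb P^2$ and $\sum\lambda_pu(p)=1$, so $\max|\lambda_p|$ is bounded below.

(iii) Write $\mathfrak t=\varphi_1\otimes f_1+\varphi_2\otimes f_2$ in a basis of $\mathsf H$. Then the third transvectant $(f_1,f_2)_3$ vanishes. Indeed, (5) has zero Weyl part. By Clebsch–Gordan, one half of that part is a constant times $(\varphi_1,\varphi_2)_1(f_1,f_2)_3$. Testing on $x^3\otimes x'^3+y^3\otimes y'^3$ shows that the constant is nonzero.

**Step 2: extension over $B$.** The tensor $\mathfrak t$ is a meromorphic modular form for the kernel of $Sp(\Lambda')\to SL(K)$. Its poles lie on the product locus.

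It has nonnegative order at cusps of divisibility $1$. To see this, use Mumford's degeneration at a general point of that boundary. The sections of the polarization on the central fibre are $\psi(x-z)+y\,\psi(x+z)$. Here $\psi$ runs over the third order elliptic theta functions and $y$ is the toric coordinate. For general $z$ they have no common zero. The fibre has trivial dualizing sheaf, and the powers of its polarization have the same cohomology as on a smooth fibre [AN]. So Step 1 extends over it.

Since $n_3=0$, all cusps act trivially on $K$. The weight $6$ form $\Phi$ of Proposition 5 vanishes on the product locus. Since $n=18$, its pullback has exactly the zeros forced by Lemma 4. Applying that lemma to $\Phi^M\mathfrak t$ for large $M$, we obtain
$$\mathfrak t\in\mathsf H\otimes H^0(B,\operatorname{Sym}^3T_B\otimes\mathcal O(-3)).$$

So $f_1,f_2$ are cubics on $\check B$, with $(f_1,f_2)_3=0$ on every line. They are linearly independent: binary cubics have no moduli, so otherwise the family would be isotrivial by (i).

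**Step 3: they span a Hesse pencil.** Suppose they have a common singular point $(0:0:1)$. On the line $y=sx+tz$, their coefficients of $xz^2$ and $z^3$ are $O(t)$ and $O(t^2)$. So $\mathfrak t$ is bounded in the frame $(x,tz)$. By (ii), the squared Hodge norm of a local generator of $\det T_B$ is at least a constant times $|t|^{-2}$. This contradicts the finiteness of the volume of $X$.

Suppose they have a fixed component. If two binary cubics with $(f_1,f_2)_3=0$ share a root, some nontrivial combination has a triple root there. This rules out an irreducible fixed conic. For a fixed line, write $f_i=xq_i$. Then the conic of $\langle q_1,q_2\rangle$ through a general point of $x=0$ must be singular at that point. This forces $q_1,q_2$ to have a common zero on $x=0$, which is a common singular point of $f_1,f_2$.

By Bertini, the pencil contains a smooth cubic $f$, and we choose coordinates with $f\in\mathsf H$. The transvectant is a contraction of the alternating trilinear form given on cubes by $\det(l_1,l_2,l_3)^3$; see [CO].

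The space of cubics is the sum of $\mathsf H$ and eight eigenlines of the Heisenberg group, with distinct nontrivial characters. Contraction with $f=a\sum x^3+b\,xyz$ pairs inverse characters. For $\omega=e^{2\pi i/3}$, the pairing of $x^3+\omega y^3+\omega^2z^3$ with its conjugate is a nonzero multiple of $a$. By symmetry, each of the four pairings vanishes only when $f$ is a triangle. Hence $\langle f_1,f_2\rangle=\mathsf H$.

Thus $\mathfrak t$ is a rank two element of $\mathsf H\otimes\mathsf H$. Modulo scalars and changes of level structure, such elements form a variety $\mathcal Z$, which is a finite quotient of $PGL_2$. It is normal and affine, and its divisor class group is torsion.

**Step 4: every point of $\mathcal Z$ comes from some $J$.** Let $\mathcal A^\circ$ be the moduli space of non-product $(1,3)$ surfaces. It is affine, being the nonvanishing locus of the cusp form $\prod_{\epsilon\text{ odd}}y_\epsilon$. Its units are constant, because its complement in the Satake compactification contains only one divisor.

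For very general $J$, Debarre's fourfold satisfies the assumptions of §2, with $N=243$ and $e=3$. Lemma 1 and Proposition 5 give $(n_1,n_3)=(18,0)$, so Step 2 provides a tensor $\mathfrak t_J$.

For every $J\in\mathcal A^\circ$, this tensor is defined over the smooth members of $|\mathcal L|$. By Hartogs in the family, it extends over all of $|\mathcal L|$. It is invariant under the translations preserving $\mathcal L$, so it lies in $\mathsf H\otimes\mathsf H$.

It has rank two. Otherwise the curves $C_b$ would have constant moduli, whereas a map from a fixed curve to $J$ is rigid up to translation. We obtain a morphism $\mu:\mathcal A^\circ\to\mathcal Z$ between threefolds.

The family $A^J$ determines the transcendental part of $H^2(J,\mathbb Q)$, through $IH^1$ of a line. So $\mu$ is quasi-finite.

For general $J$, the members of $|\mathcal L|$ are integral in codimension one. So the Radon transform of $\pi_*\mathbb Q[2]$ is the intersection complex of $A^J$, modulo constants. By inversion, $A^J$ determines the permutation representation of $\pi$. In degree six, this representation determines the cover [Pe]. So $\mu$ is birational, and it is an open immersion by Zariski's main theorem.

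Since $\mathcal A^\circ$ is affine, a nonempty complement would be a divisor. A multiple of that divisor would be principal, giving a nonconstant unit on $\mathcal A^\circ$. Hence $\mu$ is surjective, and (i) proves (a).

*Proof of (b).* Suppose $J$ has no elliptic curve of degree $2$. A general pencil then has integral members, so $d-8=b_2(\operatorname{Bl}_6J)-2=10$.

Otherwise every $C_b$ is a double cover of $J/E_1$, with involution induced by a fixed involution of $J$. The fixed curve $R$ satisfies $RE_1=4$ and $R\mathcal L=6$.

The curve $R$ is irreducible. A proper component $R_0$ would have $R_0E_1=2$ and $R_0\mathcal L=3$. The index theorem would give $2\mathcal L\equiv2R_0+3E_1$, although the class of $E_1$ is primitive.

Apart from constant factors, $H^1(C_b,\mathbb F_2)$ is the module of even subsets of the six points $R\cap C_b$, modulo complements. This four-dimensional module therefore has the same composition factors as $\Lambda'/2$.

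The curve $\pi(R)$ is Heisenberg invariant, so it has degree $6$ or $3$. In degree $6$, the monodromy on the six points is $S_6$, and the module is irreducible.

In degree $3$, the factors are two copies of the standard module of $S_3$. The monodromy around a general tangent line acts nontrivially on both. But the corresponding curve is nodal, so this monodromy is unipotent, and hence a transvection by §2. A transvection acts nontrivially on at most one factor, so this case does not occur. ∎

## 7. The polarization

**Proposition 10.** *Either $e=1$ and $d=n=30$, or $e=3$ and $(n_1,n_3)=(18,0)$.*

*Proof.* By Lemma 1, $eN$ is a square.

Suppose $e$ has a divisor in the weight $4$ row of Proposition 5. Then $n=12$, and Proposition 3 gives $N=243$ or $244$. So either $e=3a^2$ with $a\ge3$, or $61\mid e$. In both cases $e$ has a divisor in the weight $3$ row. This gives $n\le9$, a contradiction.

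Hence $e\mid24$ or $e\in\{5,9\}$. Guan's list leaves these possibilities:

| $N$ | $e$ |
|---|---|
| 225 | 1, 4, 9 |
| 242 | 2, 8 |
| 243 | 3, 12 |
| 245 | 5 |

**Case $N=225$.** Here $b_2=23$, so $n\ge d\ge30$. Proposition 5 gives $e=1$ and $n=30$.

**Case $e=3$.** Here $w=18$ and $n\le18$, so $(n_1,n_3)=(18,0)$.

**Case $e=5$.** Here $n_1+n_5/5=14$ and $n\le15$, so $n_5=0$. The group $K=(\mathbb Z/5)^2$ acts on $X$. By (∗), its nontrivial elements have only isolated fixed points.

By (1), $\chi_{\rm top}(X)=84$ is prime to $5$, so $K$ fixes a point. Some nontrivial element has eigenvalue $1$ on the tangent space there, a contradiction.

**Case $e=2$.** Here $w=22$ and $n\le24$, so $n_2\le4$. Then $3n_1+n_2=66-n_2/2>60$, contradicting Proposition 6.

**Case $e=8$.** Here $(b_2,q)=(6,0)$ and $w=11$. Proposition 6 gives
$$\tfrac16n_2+\tfrac5{12}n_4+\tfrac78n_8\le1 .$$
Since $w$ is an integer, $n_8$ is even, hence zero. So all cusps fix $K[2]$. By (∗), the sum of $w_Z$ over all three involutions is $n_2/2+n_4/4\le3$.

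For each involution, Lemma 7 gives $3\sum w_Z^2=1+\nu$, with $w_Z\in\frac14\mathbb Z$. Hence $3\mid1+\nu$, so $\nu\ge2$ and $\sum w_Z^2\ge1$. There are at least two positive terms, so $\sum w_Z>1$. Adding over the three involutions gives a contradiction.

**Case $e=12$.** Here $w=9$ and $b_2=5+q$. The lattice $\Lambda_0=\Lambda+K[2]$ has type $(1,3)$, and
$$n(\Lambda_0)=n+n_2+n_6 .$$
This number is divisible by $6$, by (3). So it is $12$ or $18$.

*Suppose $n(\Lambda_0)=12$.* Then $n=12$, $n_2=n_6=0$, all multiplicities are one, and $(b_2,q)=(5,0)$. The equation $w=9$ becomes $8n_3+9n_4+11n_{12}=36$. Its solutions are $(n_3,n_4,n_{12})=(0,4,0)$ and $(2,1,1)$. The second has $\sum jn_j=30$, contradicting (3). So every $j$ and every $k$ is a $3$-adic unit.

Proposition 3 provides a principal lattice $\Lambda_F\subset\mathbb V$ coming from a sextic. All its cusps come from type I points, and their multiplicities $k_F$ add up to $30$, the degree of the discriminant.

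Let $\Lambda'$ agree with $\Lambda$ at $3$ and with $\Lambda_F$ at all other primes. It is admissible of type $(1,3)$. Its multiplicities $k'$ are prime to $3$, and $k_F=3^ak'$ with $a\ge0$. The parity of $a$ is the same at all cusps, being determined by the ratio of the two polarizations.

By (3) and Proposition 5, $\sum k'\in\{12,15,18\}$. Odd $a$ gives $30\ge36$. Even $a$ gives $\sum k'\equiv30\pmod8$. Both are impossible.

*Suppose $n(\Lambda_0)=18$.* The left sides of (4) add up to $72$, so both inequalities are equalities. Hence $n_1+n_{12}=n_3+n_4$. Call this number $x$. Then $n_2+n_6=9-x$, and $x\le6$ by Proposition 6. The equation $w=9$ becomes
$$11n_{12}+n_4+4n_6=10x-54 .$$
So $x=6$, $n_{12}=0$, and
$$(n_1,n_2,n_3,n_4,n_6)=(6,3,0,6,0)\quad\text{or}\quad(6,2,4,2,1).$$

In the first case, $\Lambda_0$ satisfies the hypothesis of Proposition 9. But $d\le15$ and $\Lambda_0/2$ is reducible, contradicting part (b).

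In the second case, only the cusps of divisibility $4$ can act nontrivially on $K[2]$. Their total multiplicity is two and their product acts trivially. So they have the same class $g=v/2\in K$, and all cusps fix $g$.

Lemma 7 gives $Z^2=36w_Z^2$ and $\sum Z^2\equiv4\pmod8$. By (∗) and the integrality of $Z^2$, the contributions to $\sum Z^2$ are:

- $9$ from divisibility $4$;
- $0$, $9$, $18$ or $36$ from divisibility $2$;
- $0$ or $1$ from divisibility $6$.

Only $9+18+1$ satisfies the congruence. So $v/2=g$ for every cusp of even divisibility. The admissible lattice $\Lambda+\mathbb Zg$ then has type $(1,6)$ and $n=10+2\cdot5=20$. This contradicts the bound $n\le18$. ∎

## 8. Proof of Theorem A

### The surface

Suppose $e=1$. Since $n=30$, Igusa's form $\chi_{10}$ has on $B$ only the zeros forced by Lemma 4. So the general fibre is the Jacobian of a genus two curve.

The binary sextic of the universal genus two curve is $\chi_{6,8}/\chi_{10}$, where $\chi_{6,8}$ is a cusp form [CFG]. By Lemma 4, it extends to a section of $\operatorname{Sym}^6T_B\otimes\mathcal O(-6)$. Such a section is a sextic $F$ on $\check B$, and our curves are $y^2=F|_{\ell_b}$.

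The sextic is smooth. A point of multiplicity $r\ge2$ would give a line of multiplicity at least $r(r-1)$ in the discriminant, which has degree $30$. Along that line $\operatorname{rk}(T_s-1)\le r-1$, so we would have $d<30$. Let $S$ be the K3 surface $y^2=F$.

If $e=3$, let $S=J$ be the surface of Proposition 9.

In both cases we have a finite map $\pi:S\to\check B$, and all the curves $C_b=\pi^{-1}(\ell_b)$ are reduced. The universal curve $\mathcal C\to B$ is a $\mathbb P^1$-bundle over $S$. Let $C$ be its generic fibre, over $\mathbf k=\mathbb C(B)$. Then $X_{\mathbf k}$ is a torsor under an abelian subvariety of $\operatorname{Pic}_C$.

### The torsor

Since $H^3(\mathbf k,\mathbb G_m)=0$, the class of $X_{\mathbf k}$ in $H^1(\mathbf k,\operatorname{Pic}_C)$ lifts to some $\beta\in\operatorname{Br}(C)$.

**Lemma 11.** *The lift can be chosen in $\operatorname{Br}(S)$.*

*Proof.* Let $D\subset\mathcal C$ be a prime divisor over a curve $\Gamma\subset B$. The general fibre of $D\to\Gamma$ is irreducible; for $S=J$ this follows from Lemma 8.

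The fibres of $f$ are reduced in codimension one. So the torsor, and hence $\beta$, becomes trivial over the strict henselization at $\Gamma$. The residue $\eta_D$ of $\beta$ therefore comes from $H^1(\mathbb C(\Gamma),\mathbb Q/\mathbb Z)$.

Choose one $D$ over each $\Gamma$ and put $\eta_\Gamma=\eta_D$. There is a choice only over $\Gamma_0$. We make it so that the remaining divisors $D_i$ are swept out by translates of $E_1$, or of $E_1$ and $E_2$. These $D_i$ map birationally to $S$. Write $p_i:S\to S/E_i$ for the projections.

Let $\xi\in H^1(\mathbb C(\check B),\mathbb Q/\mathbb Z)$ be the sum of the corestrictions of the $\eta_\Gamma$ from the incidence surfaces over the curves $\Gamma$. It can ramify only along lines. Its residue along $\ell_b$ is $\sum_\Gamma\partial_b\eta_\Gamma$. Faddeev reciprocity on the generic fibre of $\mathcal C\to S$ gives
$$\pi^*\xi+\sum_ip_i^*(\eta_{D_i}-\eta_{\Gamma_0})=0. \tag{6}$$

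Every $C_b$ has a component that is not a fibre of any of these $p_i$, and $\pi$ is generically unramified along it. Taking the residue of (6) there shows that $\sum_\Gamma\partial_b\eta_\Gamma=0$ for all $b$.

So $\xi$ is unramified on $\check B$, hence zero. Now (6) gives $\eta_{D_i}=\eta_{\Gamma_0}$. Indeed, $p_1$ has connected fibres, and $(p_1,p_2)$ is an isomorphism when both occur.

By the Artin–Mumford sequence [AM], the $\eta_\Gamma$ are the residues of a class $\beta_0\in\operatorname{Br}(\mathbf k)$. Then $\beta-\beta_0$ is unramified, so it lies in $\operatorname{Br}(\mathcal C)=\operatorname{Br}(S)$. ∎

### Conclusion

The $\operatorname{Pic}_C$-torsor attached to $\beta\in\operatorname{Br}(S)$ parametrizes $\beta$-twisted line bundles on $C$, and $X_{\mathbf k}$ embeds in one of its components. So a dense open subset of $X$ parametrizes pairwise distinct stable twisted sheaves on $S$. Their Mukai vector $\mathbf v$ has $\mathbf v^2=C_b^2\in\{2,6\}$, and is therefore primitive.

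We use the theorems of Yoshioka, Minamide–Yanagida–Yoshioka and Bayer–Macrì on twisted moduli spaces; see [Yo] and the account in [DM]. For a generic stability condition near the large volume limit:

- if $S$ is a K3 surface and $\mathbf v^2=2$, the moduli space is a hyperkähler fourfold of K3$^{[2]}$ type;
- if $S$ is abelian and $\mathbf v^2=6$, its Albanese fibres are hyperkähler fourfolds of Kummer type.

In the second case $X$ maps into one Albanese fibre, because $X$ is simply connected. So in both cases $X$ is birational to a fourfold of the stated type. Birational hyperkähler manifolds are deformation equivalent [Hu]. This proves Theorem A, and with it Theorem B. ∎

## References

- [AM] M. Artin, D. Mumford, *Some elementary examples of unirational varieties which are not rational*, Proc. London Math. Soc. (1972).
- [AN] V. Alexeev, I. Nakamura, *On Mumford's construction of degenerating abelian varieties*, Tohoku Math. J. (1999).
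- [B23] *Hyperkähler fourfolds with $b_2=23$ are of $K3^{[2]}$ type*, arXiv:2612.04197.
- [Ba] B. Bakker, *A short proof of a conjecture of Matsushita*, arXiv:2209.00604.
- [BaL] B. Bakker, C. Lehn, *The global moduli theory of symplectic varieties*, J. Reine Angew. Math. (2022).
- [BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.
- [Br] J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).
- [Ca] G. Casnati, *The cover associated to a (1,3)-polarized bielliptic abelian surface and its branch locus*, Proc. Edinburgh Math. Soc. (1999).
- [CFG] F. Cléry, C. Faber, G. van der Geer, *Covariants of binary sextics and vector-valued Siegel modular forms of genus two*, Math. Ann. (2017).
- [CO] C. Ciliberto, G. Ottaviani, *The Hessian map*, IMRN (2022).
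- [De] O. Debarre, *On the Euler characteristic of generalized Kummer varieties*, Amer. J. Math. (1999).
- [DHMV] O. Debarre, D. Huybrechts, E. Macrì, C. Voisin, *Computing Riemann–Roch polynomials and classifying hyper-Kähler fourfolds*, J. Amer. Math. Soc. (2024).
- [DM] O. Debarre, E. Macrì, *Complete curves in the moduli space of polarized K3 surfaces and hyper-Kähler manifolds*, arXiv:2108.00429.
- [EFGMS] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, *Boundedness of some fibered K-trivial varieties*, arXiv:2507.00973.
- [EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.
- [FWZ] J. Fu, S. Wang, Z. Zheng, *A linear bound for the second Betti number of hyperkähler manifolds*, arXiv:2611.39840.
- [GPY] V. Gritsenko, C. Poor, D. Yuen, *Borcherds products everywhere*, J. Number Theory (2015).
- [GSZ] V. Gritsenko, N.-P. Skoruppa, D. Zagier, *Theta blocks*, arXiv:1907.00188.
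- [Gu] D. Guan, *On the Betti numbers of irreducible compact hyperkähler manifolds of complex dimension four*, Math. Res. Lett. (2001).
- [HO] J.-M. Hwang, K. Oguiso, *Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration*, Amer. J. Math. (2009).
- [HS] N. Hitchin, J. Sawon, *Curvature and characteristic numbers of hyper-Kähler manifolds*, Duke Math. J. (2001).
- [Hu] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. (1999).
- [Hw] J.-M. Hwang, *Lagrangian loci in moduli of abelian surfaces*, arXiv preprint (2024).
- [HX] D. Huybrechts, C. Xu, *Lagrangian fibrations of hyperkähler fourfolds*, J. Inst. Math. Jussieu (2022).
- [Ki] Y.-J. Kim, *Kodaira-type classification of singular fibers of some minimal abelian fibrations*, arXiv:2603.02347.
- [KOS] Y.-J. Kim, K. Oguiso, E. Shinder, *Obstructions for codimension one multiple fibers of Lagrangian and Calabi–Yau fibrations*, arXiv:2608.10102.
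- [Ma] D. Markushevich, *Lagrangian families of Jacobians of genus 2 curves*, J. Math. Sci. (1996).
- [Mt] D. Matsushita, *On singular fibres of Lagrangian fibrations over holomorphic symplectic manifolds*, Math. Ann. (2001).
- [Pe] R. Perlis, *On the equation $\zeta_K(s)=\zeta_{K'}(s)$*, J. Number Theory (1977).
- [Sa] J. Sawon, *On the discriminant locus of a Lagrangian fibration*, Math. Ann. (2008).
- [SY] J. Shen, Q. Yin, *Topology of Lagrangian fibrations and Hodge theory of hyper-Kähler manifolds*, Duke Math. J. (2022).
- [Yo] K. Yoshioka, *Moduli spaces of twisted sheaves on a projective variety*, Adv. Stud. Pure Math. 45 (2006).
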